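\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newcommand{\wt}{\widetilde}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\eq}{eq}
\DeclareMathOperator{\price}{price}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Fewer Quantum Queries for Graph Collision and Triangle Detection\\ via Sensitivity Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give new quantum query algorithms for graph collision and triangle detection. Both come from one sampling procedure, which reads the input bits of large sensitivity and leaves a search problem that splits into dense rectangles. All bounds hold for worst-case inputs with bounded error, and they count queries only. Our results are:
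\begin{itemize}
\item \textbf{Graph collision:} For every graph on $n$ vertices, $\wt O(n^{9/14})$ queries decide whether two marked vertices are adjacent. To our knowledge, this is the first improvement for general graphs on the exponent $2/3$ of [Magniez, Santha and Szegedy, SODA'05].
\item \textbf{Triangle detection:} $\wt O(n^{5/4-1/380})$ queries to the adjacency matrix decide whether an $n$-vertex graph contains a triangle. Hence the exponent $5/4$ of [Le Gall, FOCS'14] is not optimal.
\item \textbf{Width-two formulas:} Every $2$-DNF and every $2$-CNF on $n$ variables has quantum query complexity and approximate degree $\wt O(n^{9/14})$, improving on $O(n^{2/3})$.
\end{itemize}
\end{abstract}

\section{Introduction}

Given a known graph $G$ on $n$ vertices and query access to a string $x\in\{0,1\}^n$ that marks some of them, the \emph{graph collision} problem asks whether some edge of $G$ has both endpoints marked. Magniez, Santha and Szegedy~\cite{mss07} introduced it as a subroutine for \emph{triangle detection}, in which the graph itself is unknown and one queries its adjacency matrix. The link is that a vertex lies in a triangle exactly when its neighborhood contains an edge. Graph collision is also used in Boolean matrix multiplication~\cite{jkm12}, and it is equivalent to evaluating a known $2$-DNF on an unknown assignment.

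The quantum walk of Ambainis~\cite{amb07} solves graph collision with $O(n^{2/3})$ queries~\cite{mss07}. Better bounds are known for special graphs. The complexity is $\wt O(\sqrt n+\sqrt{\bar m})$ if $G$ has $\bar m$ non-edges~\cite{jkm12}, and $O(\sqrt n\,\alpha^{1/6})$ if $G$ has independence number $\alpha$~\cite{bel12b}. The latter bound also holds with the treewidth in place of $\alpha$~\cite{abios13}. Gavinsky and Ito~\cite{gi12} obtain $O(\sqrt n+\sqrt{\alpha^*})$, where $\alpha^*$ is the largest total degree of an independent set. None of these improves the exponent $2/3$ for all graphs, while the lower bound from unstructured search is $\Omega(\sqrt n)$.

For triangle detection, the exponent fell from $13/10$~\cite{mss07} to $35/27$~\cite{bel12a}, then to $9/7$~\cite{lms13}, and in 2014 to $5/4$~\cite{lg14}. Carette, Lauri\`ere and Magniez~\cite{clm17} removed the logarithmic factors from the last bound. Unstructured search gives the lower bound $\Omega(n)$. By contrast, the query complexities of connectivity~\cite{dhhm06} and bipartite matching~\cite{bbemn22} are known up to logarithmic factors.

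Can graph collision be solved with $O(n^{2/3-\delta})$ queries on every graph, and triangle detection with $O(n^{5/4-\delta})$ queries, for a constant $\delta>0$? We answer both questions affirmatively.

\begin{theorem}[Informal version of Theorems~\ref{thm:gc} and~\ref{thm:triangle}]
Graph collision on any $n$-vertex graph has bounded-error quantum query complexity $\wt O(n^{9/14})$. Triangle detection on $n$ vertices has bounded-error quantum query complexity $\wt O(n^{5/4-1/380})$.
\end{theorem}

Our starting point is the quantum sensitivity sampling framework of Song, Woodruff and Zhang~\cite{swz25}, which builds on~\cite{clmmps15,ag23}. That framework measures the importance of a point relative to a small sample already in hand. The total importance is bounded, so few points have to be read, and Grover search reads them at a square-root price. We apply this principle to the bits of $x$. For a prior on $x$, the sensitivity of a bit measures how far revealing it would move the marginals of all bits. We show that once no bit is sensitive, the graph must have local structure that can be searched quickly. For triangles we also use the halving chain and the uniform sampling bound from that line of work. Table~\ref{tab:results} compares our bounds with the best earlier bounds that we know of.

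\begin{table}[!ht]
\caption{Worst-case upper bounds, omitting polylogarithmic factors. Here $n$ is the number of vertices or variables. We do not claim that our exponents are tight.}
\label{tab:results}
\begin{center}
\begin{tabular}{|l|l|l|l|}\hline
 & Reference & Previous & Ours\\ \hline
Graph Collision, Queries & \cite{mss07} & $n^{2/3}$ & $n^{9/14}$\\ \hline
Triangle Detection, Queries & \cite{lg14,clm17} & $n^{5/4}$ & $n^{5/4-1/380}$\\ \hline
$2$-DNF and $2$-CNF, Approximate Degree & \cite{mss07,she18} & $n^{2/3}$ & $n^{9/14}$\\ \hline
\end{tabular}
\end{center}
\end{table}

\paragraph{Our contributions.}
\begin{itemize}
\item We define a sensitivity for input bits and show that, for every prior, a decision tree of small quantum cost makes all sensitivities small (Lemma~\ref{lem:sample}).
\item We prove that when all sensitivities are small, any large set of negatively correlated pairs has a dense rectangle (Lemma~\ref{lem:dense}). This gives a decomposition theorem for collision search (Theorem~\ref{thm:general}), and with it the bound for graph collision.
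\item We apply the decomposition at two scales inside Le Gall's algorithm. Two scales are needed in our analysis because the graph collision term is only one of four bottlenecks in that algorithm.
\end{itemize}

Several ingredients come from earlier work. Conditioning on a few variables to remove correlations is the correlation rounding of~\cite{brs11,rt12}, and we adapt its potential to rare events and to quantum prices. The alternative between a short global description and local structure is in the spirit of~\cite{abs10}. Input-dependent adversary costs appear in~\cite{by23}, and weighted decision trees in~\cite{bt20}. Lemma~\ref{lem:hide} is a form of the learning graph for a walk on subsets~\cite{amb07,bel12a,clm17}. Lemma~\ref{lem:star} is essentially the bound of~\cite{gi12}, and Lemma~\ref{lem:rect} combines that of~\cite{bel12b} with the extra pair query of~\cite{lg14,clm17}. Discarding pairs that have a sampled common neighbor is due to~\cite{mss07,lg14}. We prove each of these in the form that we need.

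\paragraph{Roadmap.} Section~\ref{sec:tech} explains the ideas, and Section~\ref{sec:conclusion} lists open problems. Complete proofs follow in the appendix. Appendix~\ref{sec:preli} sets up the tools, Appendix~\ref{sec:general} proves the decomposition theorem, and Appendices~\ref{sec:gc} and~\ref{sec:triangle} apply it to graph collision and triangle detection.

\paragraph{Quantum computation model.} An algorithm accesses its input $z$ through the unitary $|i,b\rangle\mapsto|i,b\oplus z_i\rangle$ and must be correct with probability at least $2/3$ on every input. Operations that do not depend on the input are free. Our algorithms are obtained from the adversary bound and a minimax argument, and we do not bound their gate complexity.

\section{Technical Overview}\label{sec:tech}

This section is informal. We work with \emph{costs}, which behave like squared query counts and may depend on the input. The cost of an OR is the sum of the costs of its parts, and costs can be averaged. By minimax, it is therefore enough to fix a prior $\mu$ on collision-free inputs and to achieve expected cost $\wt O(n^{9/7})$ under $\mu$. The procedure must still detect a collision in every input that has one.

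\subsection{Sampling by Sensitivity}

Let $p_u$ be the probability that $u$ is marked, given the bits read so far. If $k$ vertices are marked, a quantum walk has cost about $nk^{1/3}$. Hence the edges at vertices with $p_u<\theta$ cost only $n^{4/3}\theta^{1/3}$, and we may concentrate on the other vertices, which we call \emph{heavy}.

Learning that $w$ is marked multiplies $p_u$ by some factor $\rho_{uw}$. Reading $w$ has expected quantum price about $\sqrt{p_w}$. We define the sensitivity of $w$ as its expected influence per unit price,
\[
\sigma(w)=\sqrt{p_w}\sum_{u\text{ heavy}}\min\{(\rho_{uw}-1)_+,\ (\rho_{uw}-1)_+^2\}.
\]
Reading $w$ lowers the potential $\sum_u\ln(1+p_u/\theta)$ by $\Omega(\sqrt{p_w}\,\sigma(w))$ in expectation. This potential is $O(n\log n)$, and it plays the role of the total sensitivity. Thus, for a price of $\wt O(j)$, we can keep reading until every heavy vertex has sensitivity at most $n/j$.

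\subsection{From Negative Correlation to Dense Rectangles}

Suppose that the remaining graph is $d$-regular and that all marginals equal $q$. If $d$ is small, we search the neighborhood of each marked vertex, at cost $qnd$. Otherwise, consider a vertex $v$. It has $qd$ marked neighbors on average, but none when $v$ is marked. So its number of marked neighbors has large variance, and the endpoints of a path of length two are positively correlated on average.

Small sensitivity allows a vertex $u$ to be positively correlated with only a few vertices. The $d^2$ paths of length two from $u$ must then concentrate on a small set $Z$, and so the rectangle $Z\times N(u)$ is dense. A quantum walk inside a dense rectangle has small cost per edge. Removing such rectangles greedily gives total cost
\[
j^2+n^{3/2}j^{-1/2}\theta^{-3/4}+n\theta^{-2}+n^{4/3}\theta^{1/3}.
\]
For $j=n^{9/14}$ and $\theta=n^{-1/7}$, all four terms equal $n^{9/7}$.

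\subsection{Triangle Detection at Two Scales}

Le Gall samples $s$ vertices and checks that none lies in a triangle. The remaining \emph{candidate} pairs are those with no common neighbor in the sample. He then walks over sets of $a$ vertices, and for each possible apex $w$ he searches the candidate pairs in $N(w)$ for an edge. The dominant terms of the query count are
\[
n\sqrt s+as+n^{3/2}a^{-1/3}+n^{3/2}s^{-1/2}.
\]
The first and last terms alone force the exponent $5/4$. We remove the first by halving the set of apexes repeatedly. At the last level where a given edge still has an apex, the deeper levels form a sample that cannot discard this edge, so the sample needs no check.

The third term comes from graph collision. Here, however, a negative input has many marked candidate pairs, and these need not be negatively correlated. Our decomposition searches all pairs except a residual set, whose size is at most about $\theta^{-2}$ times the number of marked candidate pairs. To search the residual set we use a second walk, with smaller $a$ and larger $s$. The larger sample makes marked candidate pairs rarer, and a second application of the decomposition finishes the search.

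\section{Conclusion}\label{sec:conclusion}

Reading the sensitive bits of the input exposes enough structure to lower the query exponents of graph collision and triangle detection. Three questions remain open.
\begin{itemize}
\item \textbf{Tight exponents.} We prove no new lower bound. In particular, we do not know whether $n^{1/2+o(1)}$ queries suffice for graph collision.
\item \textbf{Search among many collisions.} Suppose that $B$ edges have both endpoints marked, and one further query tests such an edge. Can an edge that passes the test be found with $\wt O(n^{9/14}+\sqrt B)$ queries? Our gain for triangles is small because we do not have such a bound.
\item \textbf{Time efficiency.} Our decision trees depend on a worst-case prior. Can the sensitivities be replaced by quantities that are efficiently computable from the graph and the sample?
\end{itemize}

\appendix

\section{Preliminaries}\label{sec:preli}

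\subsection{Notation}

We write $\wt O(\cdot)$, $\lesssim$ and $\gtrsim$ for bounds that hold up to a fixed polylogarithmic factor in $n$. Let $a_+=\max\{a,0\}$. For a string $x$, let $x_R$ be its restriction to $R$ and $|x|$ its number of ones. A random subset \emph{of rate $r$} contains each element independently with probability $r$. For a set $H$ of pairs, $H[R]$ is the set of pairs in $H$ with both endpoints in $R$. A maximum over the empty set is $0$.

\subsection{Costs and Quantum Primitives}

\begin{definition}[Cost]\label{def:cost}
Let $\mathcal Z\subseteq\{0,1\}^M$. A kernel $\kappa:\mathcal Z\times\mathcal Z\to\mathbb R$ \emph{has cost} $W:\mathcal Z\to[0,\infty]$ if there are real vectors $\alpha_{z,i}$ and $\beta_{z,i}$ such that $\sum_i\|\beta_{z',i}\|^2\le1$ for all $z'$, and every $z$ with $W(z)<\infty$ satisfies
\[
\sum_i\|\alpha_{z,i}\|^2\le W(z)\qquad\text{and}\qquad\sum_{i:\,z_i\ne z'_i}\langle\alpha_{z,i},\beta_{z',i}\rangle=\kappa(z,z')\quad\text{for all }z'.
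\]
We identify a function $g$ on $\mathcal Z$ with the kernel $\kappa(z,z')=g(z')$. A cost stated \emph{at} certain inputs is infinite at all others. A cost holds \emph{within} $\mathcal C\subseteq\mathcal Z$ if it holds when $\mathcal Z$ is replaced by $\mathcal C$.
\end{definition}

We use two external results on quantum algorithms. The first is the tightness of the general adversary bound for partial Boolean functions, stated for its dual program after rescaling the two families of vectors.

\begin{lemma}[\cite{hls07,rei11}]\label{lem:adv}
Let $P,N\subseteq\{0,1\}^M$ be disjoint. If $\one_P$ has a constant cost $c$ at the inputs in $N$, then a bounded-error quantum algorithm distinguishes $P$ from $N$ with $O(\sqrt c)$ queries. Conversely, if $Q$ queries suffice, then $\one_P$ has cost $O(Q^2)$ at the inputs in $N$.
\end{lemma}

\begin{lemma}[\cite{bhmt02}]\label{lem:count}
With $O(\sqrt a)$ queries to $x\in\{0,1\}^a$, a quantum algorithm outputs a number in $[\frac34|x|,\frac54|x|]$ with probability at least $2/3$.
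\end{lemma}

\subsection{Properties of Costs}

\begin{definition}[Weighted Decision Tree]
A weighted decision tree is a deterministic decision tree with a number $\omega>0$ at each internal node. The outgoing edge for answer $0$ has length $\omega$, and the edge for answer $1$ has length $1/\omega$. We write $\tau(z)$ for the leaf reached by $z$ and $\len(z)$ for the length of its path. The \emph{depth} is $\max_z\len(z)$. We identify a leaf with the set of inputs that reach it.
\end{definition}

\begin{lemma}\label{lem:rules}
Costs obey the following rules.
\begin{itemize}
\item[(R1)] Let $\kappa_e$ have cost $W_e$ for each $e$ in a finite set. If numbers $\pi_e>0$ and functions $c_e$ satisfy $\sum_ec_e(z')^2/\pi_e\le1$ for all $z'$, then $\sum_ec_e(z')\kappa_e(z,z')$ has cost $\sum_e\pi_eW_e$.
\item[(R2)] Let $g_e\ge0$ have cost $W_e$. Then $\max_eg_e$ has cost $\sum_eW_e$, an average $\E_eg_e$ has cost $\E_eW_e$, and any $g$ with $0\le g\le cg_e$ has cost $c^2W_e$. A sum of $m$ kernels has cost $m$ times the sum of their costs.
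\item[(R3)] A kernel that has costs $W_1$ and $W_2$ has cost $2\min\{W_1,W_2\}$.
\item[(R4)] If $\kappa$ has cost $W$ within each class of a partition of $\mathcal Z$, then $\kappa(z,z')\cdot\one[z,z'\text{ lie in the same class}]$ has cost $W$.
\item[(R5)] For a weighted decision tree, $\one[\tau(z)\ne\tau(z')]/\sqrt{\len(z')}$ has cost $\len(z)$, where $0/0=0$. If the depth is $D$ and $g:\mathcal Z\to[0,1]$ has cost $W$ within each leaf, then $g$ has cost $2D^2+2W$.
\item[(R6)] The function $z_i$ has cost $1$ at inputs with $z_i=0$. If $g:\mathcal Z\to[0,1]$ has cost $W$, then $z_i\cdot g$ has a cost that equals $2$ when $z_i=0$ and $2W(z)$ when $z_i=1$.
\end{itemize}
\end{lemma}

\begin{proof}
For (R1), take $\alpha=\bigoplus_e\sqrt{\pi_e}\,\alpha^e$ and $\beta=\bigoplus_ec_e\pi_e^{-1/2}\beta^e$. Each part of (R2) is a special case. For a maximum, take $\pi_e=1$ and let $c_e(z')$ indicate the first maximizer. For an average, let $c_e=\pi_e$ be the probability of $e$. For domination, take $\pi_e=c^2$ and $c_e=g/g_e$. For a sum, take $\pi_e=m$ and $c_e=1$.

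For (R3), take $\beta=(\beta^1\oplus\beta^2)/\sqrt2$, and let $\alpha_z$ be $\sqrt2\,\alpha_z^1\oplus0$ or $0\oplus\sqrt2\,\alpha_z^2$ according to which cost is smaller at $z$. For (R4), place the vectors of different classes in orthogonal subspaces.

For (R5), take orthonormal vectors $e_b$ indexed by the nodes. Let $\alpha_{z,i}=\sum_b\sqrt{\ell_b(z)}\,e_b$, where $b$ ranges over the nodes on the path of $z$ that query $i$, and $\ell_b(z)$ is the length of the edge that $z$ takes at $b$. Let $\beta_{z,i}=\alpha_{z,i}/\sqrt{\len(z)}$. Only the node where the paths of $z$ and $z'$ split contributes to $\sum_{i:z_i\ne z'_i}\langle\alpha_{z,i},\alpha_{z',i}\rangle$, and it contributes $\sqrt{\omega\cdot\omega^{-1}}=1$. This proves the first claim. By (R1), $g(z')\one[\tau(z)\ne\tau(z')]$ then has cost $D^2$. By (R4), $g(z')\one[\tau(z)=\tau(z')]$ has cost $W$. Their sum is $g$.

For (R6), take the scalars $\alpha_{z,i}=1$ and $\beta_{z',i}=z'_i$, with all other vectors zero. The product $z_i\cdot g$ is dominated by both factors, so (R2) and (R3) apply.
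\end{proof}

The next lemma takes the place of a quantum walk on subsets. Its checking term is an average over the subsets, which we will need.

\begin{lemma}[Walk on Subsets]\label{lem:hide}
Let $h\in\{1,2\}$, and let a set $I$ of size $N\ge h$ index disjoint blocks of at most $L\ge1$ input bits. Suppose that each $z\in\mathcal Z$ has at most $k\ge1$ ones in these blocks in total. For each $R\subseteq I$, let $g_R:\mathcal Z\to[0,1]$ have cost $W_R$ within every class of inputs that agree on the blocks of $R$. Let $R$ be random of rate $r\in(0,1/2]$. Then
\[
g(z):=\max_{K\subseteq I,\ |K|=h}\E[g_R(z)\mid K\subseteq R]
\]
has cost $O(r^2NLk+r^{1-h}NL^2+r^{-h}\E_RW_R)$.
\end{lemma}

\begin{proof}
Let $\pi(R)$ be the probability of $R$, and let $\eq(R)$ be the kernel indicating that $z$ and $z'$ agree on the blocks of $R$. For each $z'$, fix a maximizing set $K=\{u_1,\dots,u_h\}$. For $R\subseteq I\setminus K$, put
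\[
R^\ell=R\cup\{u_1,\dots,u_\ell\},\qquad c(R)=(1-r)^{-h}\pi(R)\,g_{R^h}(z').
\]
These coefficients depend only on $z'$. They satisfy $\sum_Rc(R)=g(z')\le1$ and $c(R)\le4r^{-\ell}\pi(R^\ell)$ for $0\le\ell\le h$. Telescoping gives
\[
g(z')=\sum_Rc(R)\Big[(1-\eq(R))+\sum_{\ell=1}^h\eq(R^{\ell-1})\,(1-\eq(\{u_\ell\}))+\eq(R^h)\Big].
\]
We bound the $h+2$ resulting kernels with (R1), and then add them with (R2).

\emph{The first kernel.} Read the blocks of $R$ with a tree that has $\omega=\sqrt{k/(NL)}$ at every node, and let $\len_R$ be its path length. Every input satisfies $\E_R\len_R(z)\le D:=2r\sqrt{NLk}$. Apply (R1) to the kernels of (R5), with coefficients $c(R)\sqrt{\len_R(z')}$ and weights $16D\pi(R)$. The condition of (R1) holds because $c(R)\le4\pi(R)$. The cost is at most $16D^2$.

\emph{The kernel for $\ell$.} For each pair $(R',u)$, the kernel $\eq(R')(1-\eq(\{u\}))$ has cost $L^2$ by (R5), (R1) and (R4). Give this pair the weight $4r^{1-\ell}\pi(R')$. The pair $(R^{\ell-1},u_\ell)$ has coefficient $c(R)$, and all other pairs have coefficient $0$. Each coefficient is at most its weight, and the coefficients sum to at most $1$, so (R1) applies. The cost is at most $4r^{1-\ell}NL^2$.

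\emph{The last kernel.} It equals $\sum_{R'\supseteq K}r^{-h}\pi(R')\,g_{R'}(z')\eq(R')$. By (R4), $g_{R'}(z')\eq(R')$ has cost $W_{R'}$. Give every $R'$ the weight $r^{-h}\pi(R')$. Since $\sum_{R'\supseteq K}r^{-h}\pi(R')=1$, (R1) gives the cost $r^{-h}\E_RW_R$.
\end{proof}

\begin{lemma}[Minimax]\label{lem:minimax}
Let $\mathcal F$ be a family of real functions on a nonempty finite set. Suppose that for every distribution $\mu$ on this set, some $F\in\mathcal F$ has $\E_\mu F\le c$. Then some finite convex combination of members of $\mathcal F$ is less than $c+1$ everywhere.
\end{lemma}

\begin{proof}
Otherwise a hyperplane separates the convex hull of $\mathcal F$ from the open set of functions that are less than $c+1$ everywhere. Its normal is nonnegative, so we can scale it to a distribution $\mu$. Then $\E_\mu F\ge c+1$ for all $F\in\mathcal F$, a contradiction.
\end{proof}

\section{A Sensitivity Sampling Framework for Collision Search}\label{sec:general}

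In this section $n\ge2$, and $U,V$ are disjoint sets of size at most $n$. An input is a pair $(x,y)$ with $x\in\{0,1\}^{U\cup V}$ and $y\in\{0,1\}^{U\times V}$. For a known edge set $H\subseteq U\times V$, define
\[
f_H(x,y)=\max_{uv\in H}x_ux_vy_{uv},\qquad B_H(x)=\sum_{uv\in H}x_ux_v.
\]
\emph{Every cost of $f_H$ is stated at the inputs with $f_H=0$}, and its value there will depend only on $x$. By (R2), if $H$ is partitioned into pieces, then the sum of the costs of the pieces is a cost of $f_H$. We fix parameters $\theta\in[1/n,1]$ and $j\ge\theta^{-1/2}$, and we set
\[
\Gamma=\Gamma(n,j,\theta):=n^{3/2}j^{-1/2}\theta^{-3/4}+n\theta^{-2}.
\]

\subsection{Stars and Rectangles}

Both lemmas below also hold with $U$ and $V$ exchanged.

\begin{lemma}\label{lem:star}
The function $f_H$ has cost $2|U|+4\sum_{uv\in H}x_u$.
\end{lemma}

\begin{proof}
Write $f_H=\max_ux_u\cdot\max_{v:uv\in H}x_vy_{uv}$. By (R6), $x_vy_{uv}$ has cost $2$ wherever it vanishes. If $f_H=0$ and $x_u=1$, it vanishes for every edge at $u$. Now apply (R2), (R6) and (R2) again.
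\end{proof}

\begin{lemma}\label{lem:rect}
Let $H\subseteq Z\times Z'$, where $Z\subseteq U$ has size $a\ge1$ and $Z'\subseteq V$ has size $b\ge1$. Then $f_H$ has cost
\[
O\big(a\log(2a)+b+(ab^2|x_Z|)^{1/3}+B_H(x)\big).
\]
\end{lemma}

\begin{proof}
For each $k\in\{1,2,4,\dots\}$ with $k<2a$, let $g_k=f_H\cdot\one[k/2<|x_Z|\le k]$. Then $f_H=\max_kg_k$. We give two costs for $g_k$.

First, Lemma~\ref{lem:count} distinguishes $k/2<|x_Z|\le k$ from $|x_Z|\notin(k/4,2k)$ with $O(\sqrt a)$ queries. By Lemma~\ref{lem:adv} and (R2), $g_k$ has cost $O(a)$ at inputs with $|x_Z|\notin(k/4,2k)$.

Second, apply Lemma~\ref{lem:hide} within the inputs with $|x_Z|\le2k$. Take $I=Z$, the single-bit blocks $x_u$, $h=1$ and $g_R=f_{H\cap(R\times Z')}$. Once $x_R$ is fixed,
\[
g_R=\max_{v\in Z'}\ x_v\cdot\max\{y_{uv}:u\in R,\ x_u=1,\ uv\in H\}
\]
has cost $2b+2B_{H\cap(R\times Z')}(x)$ by (R6) and (R2). The mean of this cost over $R$ is $2b+2rB_H(x)$. The function produced by the lemma dominates $f_H$. Since $g_k$ vanishes when $|x_Z|>2k$, we may set $\beta=0$ at those inputs. So $g_k$ has cost $O(r^2ak+a+b/r+B_H(x))$ at inputs with $f_H=0$ and $|x_Z|\le2k$. For $r=\min\{1/2,(b/(ak))^{1/3}\}$, this is $O(a+b+(ab^2k)^{1/3}+B_H(x))$.

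Combine the two costs with (R3) and sum over $k$. An input needs the second cost for at most three values of $k$, and each of them satisfies $k<4|x_Z|$.
\end{proof}

\subsection{Sampling by Sensitivity}

\begin{definition}[Sensitivity]
Let $\nu$ be a distribution on $\{0,1\}^{U\cup V}$, with marginals $p_u=\Pr_\nu[x_u=1]$. A vertex $u$ is \emph{heavy} if $p_u\ge\theta$, and \emph{light} otherwise. For heavy vertices $u$ and $w$, possibly equal, let
\[
\rho_{uw}=\frac{\Pr_\nu[x_u=x_w=1]}{p_up_w}.
\]
With $\phi(a)=\min\{a,a^2\}$, the \emph{sensitivity} of a heavy vertex $w$ is
\[
\sigma(w)=\sqrt{p_w}\sum_{u\text{ heavy}}\phi\big((\rho_{uw}-1)_+\big).
\]
We call $\nu$ \emph{stable} if $\sigma(w)\le n/j$ for every heavy $w$.
\end{definition}

\begin{algorithm}[!ht]
\caption{Reading the sensitive bits of $x$ under a prior $\mu$.}\label{alg:sample}
\begin{algorithmic}[1]
\Procedure{ReadSensitive}{$\mu,j,\theta$}
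\State $\nu\gets\mu$, \ $\ell\gets64j\ln(2n)$
\While{$\nu$ is not stable and the path length is at most $3\ell\lceil2\log_2n\rceil$}
\State Let $w$ be the first heavy vertex with $\sigma(w)>n/j$
\State Query $x_w$ at a node with $\omega=\sqrt{p_w}$
\State Condition $\nu$ on the answer
\EndWhile
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:sample}
For every prior $\mu$, Algorithm~\ref{alg:sample} defines a weighted decision tree on all of $\{0,1\}^{U\cup V}$, of depth $O(j\log^2n)$. With probability at least $1-n^{-2}$ over $x\sim\mu$, the posterior at the leaf $\tau(x)$ is stable.
\end{lemma}

\begin{proof}
A vertex with $p_w=1$ has sensitivity $0$, and a vertex with $p_w=0$ is light. So both answers to every query have positive probability, and no bit is read twice. The tree is therefore defined on every input, including those outside the support of $\mu$. Each edge has length at most $\theta^{-1/2}\le\ell$, which gives the depth bound.

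For the second claim, consider the tree without the length cutoff. Let
\[
\Psi(\nu)=\sum_{u\in U\cup V}\ln(1+p_u/\theta)\in[0,2n\ln(2n)].
\]
Suppose that $w$ is queried. Let $p'_u$ be the new marginals, and put $\delta_u=(p'_u-p_u)/(p_u+\theta)$. Since $\E\delta_u=0$, the expected decrease of $\Psi$ is $\sum_u\E[\delta_u-\ln(1+\delta_u)]$. Each term $\delta-\ln(1+\delta)$ is nonnegative, and for $\delta\ge0$ it is at least $\delta^2/(2+2\delta)\ge\phi(\delta)/4$.

With probability $p_w$ the answer is $1$. In that case $p'_u=\rho_{uw}p_u$ for heavy $u$, so $\delta_u\ge(\rho_{uw}-1)/2$ whenever $\rho_{uw}\ge1$. Since $\phi(a/2)\ge\phi(a)/4$, the expected decrease is at least
\[
\frac{p_w}{16}\sum_{u\text{ heavy}}\phi\big((\rho_{uw}-1)_+\big)=\frac{\sqrt{p_w}\,\sigma(w)}{16}>\frac{\sqrt{p_w}\,n}{16j}.
\]
The expected length of this step is at most $2\sqrt{p_w}$. Summing over steps, the expected remaining length from any node is at most $(32j/n)\cdot2n\ln(2n)=\ell$.

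By Markov's inequality, the remaining length from any node exceeds $2\ell$ with probability at most $1/2$. If a path is longer than $3\ell(i+1)$, then more than $2\ell$ remains at its first node beyond length $3\ell i$. By induction, the length exceeds $3\ell i$ with probability at most $2^{-i}$. Take $i=\lceil2\log_2n\rceil$.
\end{proof}

\subsection{Negative Correlation Forces Dense Rectangles}

We call a pair $uv\in U\times V$ \emph{negative} if both endpoints are heavy and $\rho_{uv}\le1/2$.

\begin{lemma}\label{lem:dense}
Let $\nu$ be stable and $q\in[\theta,1]$. Let $F$ be a set of $m\ge\Gamma/q$ negative pairs $uv$, each with $q\le p_u\le2q$ and $p_v\ge q$. Then there are $Z\subseteq U$ and $Z'\subseteq V$ such that $e:=|F\cap(Z\times Z')|\ge1$ and
\[
\price(Z,Z'):=|Z|+|Z'|+(q|Z|^2|Z'|^2)^{1/3}\lesssim\Gamma\cdot\frac em.
\]
\end{lemma}

\begin{proof}
Let $d=m/(2n)$, and repeatedly delete vertices of degree less than $d$. This deletes fewer than $m$ edges, so a nonempty subgraph of minimum degree at least $d$ remains. Degrees and neighborhoods below refer to this subgraph. For vertices $u,u'$ on its $U$ side, let
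\[
c(u,u')=|N(u)\cap N(u')|,\qquad\Pi_u=\sum_{u'}c(u,u')=\sum_{v\in N(u)}\deg v\ge d\deg u.
\]

\emph{Step 1: paths of length two are positively correlated.} For $v$ on the $V$ side, let $T_v=\sum_{u\in N(v)}x_u$. The edges at $v$ are negative, so $\Cov(T_v,x_v)\le-\frac12qp_v\deg v$. The Cauchy--Schwarz inequality and $\Var x_v\le p_v$ give $\Var T_v\ge\frac14q^3(\deg v)^2$. On the other hand,
\[
\Var T_v=\sum_{u,u'\in N(v)}p_up_{u'}(\rho_{uu'}-1)\le4q^2\sum_{u,u'\in N(v)}(\rho_{uu'}-1)_+.
\]
We sum over $v$ and use $\sum_v(\deg v)^2=\sum_u\Pi_u$. It follows that some vertex $u$ satisfies
\begin{equation}\label{eq:paths}
\sum_{u'}c(u,u')(\rho_{uu'}-1)_+\ge q\,\Pi_u/16.
\end{equation}
Fix this $u$, and write $\Pi=\Pi_u$ and $\xi_{u'}=(\rho_{uu'}-1)_+$.

\emph{Step 2: the paths concentrate.} Group the nonzero values of $c(u,u')$ into $O(\log n)$ dyadic ranges. By~\eqref{eq:paths}, there is $\gamma\ge1$ such that the set $Z=\{u':\gamma\le c(u,u')<2\gamma\}$ is nonempty and
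\[
\gamma\sum_{u'\in Z}\xi_{u'}\gtrsim q\Pi,\qquad\gamma|Z|\le\Pi.
\]
Stability gives $\sum_{u'}\phi(\xi_{u'})\le\Lambda:=n/(j\sqrt q)$. We claim that
\begin{equation}\label{eq:three}
\gamma\gtrsim\frac{q^2\Pi}{\Lambda},\qquad\gamma|Z|\gtrsim q^2\Pi,\qquad\gamma^3|Z|\gtrsim\frac{q^4\Pi^3}{\Lambda^2}.
\end{equation}
At least half of $\sum_{u'\in Z}\xi_{u'}$ comes from one of the following two kinds of terms.
\begin{itemize}
\item \emph{Terms with $\xi_{u'}\le1$.} Their sum is at most $|Z|$, and by Cauchy--Schwarz it is at most $\sqrt{\Lambda|Z|}$. Hence $\gamma|Z|\gtrsim q\Pi$ and $\gamma^2|Z|\gtrsim q^2\Pi^2/\Lambda$. Dividing the second bound by $\gamma|Z|\le\Pi$ gives $\gamma\gtrsim q^2\Pi/\Lambda$. The product of the last two bounds is the third part of~\eqref{eq:three}.
\item \emph{Terms with $\xi_{u'}>1$.} Their sum is at most $\Lambda$. It is also at most $|Z|/q$, because $\rho_{uu'}\le1/q$. Hence $\gamma\gtrsim q\Pi/\Lambda$ and $\gamma|Z|\gtrsim q^2\Pi$. The square of the first bound times the second is the third part of~\eqref{eq:three}.
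\end{itemize}
Since $q\le1$, all of~\eqref{eq:three} holds in both cases.

\emph{Step 3: the price.} Let $Z'=N(u)$, so that $e\ge\gamma|Z|$. Using~\eqref{eq:three}, $\Pi\ge d|Z'|$ and $|Z'|\ge d$, we get
\[
\frac{\price(Z,Z')}{e}\le\frac1\gamma+\frac{|Z'|}{\gamma|Z|}+\Big(\frac{q|Z'|^2}{\gamma^3|Z|}\Big)^{1/3}\lesssim\frac{\Lambda}{q^2d^2}+\frac1{q^2d}+\frac{\Lambda^{2/3}}{q\,d^{4/3}}.
\]
Multiply by $m$, substitute $d=m/(2n)$, and use $m\ge\Gamma/q$. This gives
\[
\frac me\cdot\price(Z,Z')\lesssim\frac{\Lambda n^2/q}{\Gamma}+\frac n{q^2}+\frac{(\Lambda n^2/q)^{2/3}}{\Gamma^{1/3}}.
\]
Since $q\ge\theta$, we have $\Lambda n^2/q=n^3j^{-1}q^{-3/2}\le\Gamma^2$ and $n/q^2\le\Gamma$. So each of the three terms is at most $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:negative}
Let $\nu$ be stable, and let $F$ be any set of negative pairs. Then $f_F$ has a cost $W$ with $\E_\nu W\le\wt O(\Gamma)+O(\E_\nu B_F)$.
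\end{lemma}

\begin{proof}
Classify each pair by the side of its endpoint of smaller marginal, and by the value $q\in\{\theta,2\theta,4\theta,\dots\}$ for which that marginal lies in $[q,2q)$. There are $O(\log n)$ classes, so it suffices to treat one of them. By symmetry, we assume that the smaller marginal is on the $U$ side.

While $m\ge\Gamma/q$ pairs remain, apply Lemma~\ref{lem:dense} and remove the piece $F'$ formed by the $e$ remaining pairs in $Z\times Z'$. The set $Z$ consists of endpoints of pairs in the class, so $\E_\nu|x_Z|\le2q|Z|$. By Lemma~\ref{lem:rect} and Jensen's inequality, this piece has expected cost $\wt O(\price(Z,Z'))+O(\E_\nu B_{F'})$. The ratios $e/m$ of all steps sum to at most $\sum_{i\le n^2}1/i=O(\log n)$, so the prices sum to $\wt O(\Gamma)$. The pieces are disjoint, so the terms $B_{F'}$ sum to at most $B_F$.

At the end, fewer than $\Gamma/q$ pairs remain. By Lemma~\ref{lem:star}, their expected cost is at most $2n+8\Gamma=O(\Gamma)$.
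\end{proof}

\subsection{The Decomposition Theorem}

\begin{definition}[Plan]
A \emph{plan} for $H$ consists of a weighted decision tree on $x$ of depth $O(j\log^2n)$, a \emph{residual set} $H_\tau\subseteq H$ for each leaf $\tau$, and a finite function $W(x)$, such that $f_{H\setminus H_\tau}$ has cost $W$ within each leaf $\tau$.
\end{definition}

\begin{theorem}\label{thm:general}
For every $H\subseteq U\times V$, the following statements hold.
\begin{enumerate}
\item[(i)] At inputs with $B_H(x)=0$, the function $f_H$ has cost $\wt O(j^2+\Gamma+n^{4/3}\theta^{1/3})$.
\item[(ii)] The function $f_H$ has cost $\wt O(j^2+\Gamma)+O(\theta|H|+B_H(x)/\theta)$.
\item[(iii)] There is a finitely supported distribution over plans for $H$ such that, for every $x$,
\[
\E\big[W(x)+\theta^2|H_{\tau(x)}|\big]\le\wt O(\Gamma+n^{4/3}\theta^{1/3})+O(B_H(x)).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
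Fix a prior $\mu$ on $x$, and take the tree of Lemma~\ref{lem:sample}. At an unstable leaf, we use the cost $6n^2$ for all of $H$ from Lemma~\ref{lem:star}, and we set $H_\tau=\emptyset$. These leaves contribute at most $6$ in expectation.

At a leaf with stable posterior $\nu$, partition $H$ into three sets. Let $H^0$ be the edges with a light endpoint, $H^-$ the negative edges, and $H^+$ the others.
\begin{itemize}
\item By Lemma~\ref{lem:negative}, $H^-$ has expected cost $\wt O(\Gamma)+O(\E_\nu B_H)$.
\item Split $H^0$ into the edges with a light endpoint in $U$ and the rest. Apply Lemma~\ref{lem:rect} to each nonempty part, with $Z$ the set of light vertices on the relevant side. Since $\E_\nu|x_Z|\le\theta n$, the expected cost is
\begin{equation}\label{eq:light1}
\wt O(n+n^{4/3}\theta^{1/3})+O(\E_\nu B_H).
\end{equation}
Alternatively, Lemma~\ref{lem:star} applied from the light side gives the expected cost
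\begin{equation}\label{eq:light2}
O(n+\theta|H|).
\end{equation}
\item Each $uv\in H^+$ has $p_u,p_v\ge\theta$ and $p_up_v<2\Pr_\nu[x_u=x_v=1]$. Therefore
\begin{equation}\label{eq:plus}
\theta^2|H^+|\le\theta\sum_{uv\in H^+}p_u\le2\E_\nu B_H.
\end{equation}
By Lemma~\ref{lem:star}, $H^+$ has expected cost $O(n+\E_\nu B_H/\theta)$.
\end{itemize}
We now average over the leaves and remove the prior. Recall that $\Gamma\ge n$.

For (i), consider only priors supported on $\{x:B_H(x)=0\}$. Then $H^+=\emptyset$ by~\eqref{eq:plus}. Using~\eqref{eq:light1} and (R5), we obtain a cost of $f_H$ whose mean under $\mu$ obeys the stated bound. By Lemma~\ref{lem:minimax}, a convex combination of such costs obeys it at every $x$ with $B_H(x)=0$. By (R2), this combination is again a cost of $f_H$.

For (ii), allow all priors, and use~\eqref{eq:light2} together with the cost of $H^+$. For an absolute constant $C$, we obtain a cost $W$ of $f_H$ with
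\[
\E_\mu[W-CB_H/\theta]\le\wt O(j^2+\Gamma)+O(\theta|H|).
\]
Apply Lemma~\ref{lem:minimax} to the functions $W-CB_H/\theta$, and then apply (R2).

For (iii), use~\eqref{eq:light1} and set $H_\tau=H^+$ at each stable leaf. By~\eqref{eq:plus}, for an absolute constant $C$ the resulting plan satisfies
\[
\E_{x\sim\mu}\big[W(x)+\theta^2|H_{\tau(x)}|-CB_H(x)\big]\le\wt O(\Gamma+n^{4/3}\theta^{1/3}).
\]
Lemma~\ref{lem:minimax} gives the required distribution over plans.
\end{proof}

\section{Quantum Graph Collision}\label{sec:gc}

\begin{theorem}\label{thm:gc}
For every graph $G$ on $n$ vertices, with loops allowed, there is a bounded-error quantum algorithm that makes $\wt O(n^{9/14})$ queries to $x\in\{0,1\}^n$ and decides whether $x_u=x_v=1$ for some edge $uv$ of $G$.
\end{theorem}

\begin{proof}
Let $U$ and $V$ be two copies of the vertex set, both marked according to $x$. Let $H$ contain the pairs that are edges of $G$, and set every $y_{uv}$ to $1$. A query to this input takes at most one query to $x$. If there is a collision, then $f_H=1$, and otherwise $B_H=0$. Apply Theorem~\ref{thm:general}(i) with $j=n^{9/14}$ and $\theta=n^{-1/7}$. Then
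\[
j^2=n^{3/2}j^{-1/2}\theta^{-3/4}=n\theta^{-2}=n^{4/3}\theta^{1/3}=n^{9/7},
\]
and Lemma~\ref{lem:adv} completes the proof.
\end{proof}

\begin{corollary}
Every $2$-DNF and every $2$-CNF on $n$ variables has bounded-error quantum query complexity and approximate degree $\wt O(n^{9/14})$.
\end{corollary}

\begin{proof}
For a $2$-DNF, take the $2n$ literals as vertices and the terms as edges, and mark the true literals. A $2$-CNF is the negation of a $2$-DNF. The acceptance probability of a $Q$-query algorithm is a polynomial of degree at most $2Q$~\cite{bbcmw01}, which gives the degree bound.
\end{proof}

\section{Quantum Triangle Detection}\label{sec:triangle}

By taking three copies $U,V,X$ of the vertex set, we may assume that the input is a tripartite graph with parts of size $n$. We write $y_{uv}$ for the bits between $U$ and $V$, and $x^w\in\{0,1\}^{U\cup V}$ for the neighborhood of $w\in X$. After adding isolated vertices, which increases $n$ by at most a constant factor, we have $n=t^{380}$ for a power of two $t\ge2$. We use the parameters
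\[
s_1=t^{192},\quad s_2=t^{216},\quad a_1=t^{282},\quad a_2=t^{258},\quad\theta_1=t^{-12},\quad\theta_2=\theta_1^2,\quad j=t^{162},
\]
and the rates $r_i=a_i/n\le1/2$. Define
\begin{align*}
\Phi_1&:=j^2+\Gamma(a_1,j,\theta_1)+a_1^{4/3}\theta_1^{1/3}=t^{324}+t^{351}+t^{306}+t^{372},\\
\Phi_2&:=j^2+\Gamma(a_2,j,\theta_2)=t^{324}+t^{324}+t^{306}.
\end{align*}
All costs in this section are stated at triangle-free inputs. At such an input, $f_F(x^w,y)=0$ for every $F\subseteq U\times V$ and every $w\in X$.

\subsection{Searching at Two Scales}

Fix sets $S_1\subseteq S_2\subseteq A\subseteq X$. The \emph{$i$-th signature} of $u\in U\cup V$ is the block $(x^w_u)_{w\in S_i}$, and we set $L_i=|S_i|+1$. The second signature contains the first. Let $\Delta_i\subseteq U\times V$ be the set of pairs with no common neighbor in $S_i$, so that $\Delta_2\subseteq\Delta_1$, and let
\[
D_i=\sum_{w\in A}B_{\Delta_i}(x^w).
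\]
We call a triangle $uvw$ \emph{exposed} if $w\in A$ and $uv\in\Delta_2$.

\begin{lemma}\label{lem:exposed}
The indicator that the input has an exposed triangle has cost
\[
\wt O\Big(\sum_{i=1}^2\Big(a_i^2L_i^2+\frac{n^2L_i^2}{a_i}+\frac{n^3\Phi_i}{a_i^2}\Big)+D_1+\frac{D_2}{\theta_2}\Big).
\]
\end{lemma}

\begin{proof}
Let $R'\subseteq U\cup V$ be random of rate $r_2$. Let $Y\subseteq U\cup V$ be an independent random subset, whose rate is chosen so that $R=Y\cup R'$ has rate $r_1$. Given $R$, the set $R'$ is a random subset of $R$ of rate $r_2/r_1$.

For each vertex set $R$ and each bipartite graph on it, fix a distribution over plans from Theorem~\ref{thm:general}(iii), with parameters $(\max\{|R|,a_1\},j,\theta_1)$. Below, a random plan $\mathsf P$ is always drawn from the distribution for $\Delta_1[R]$. This graph is determined by the first signatures of the vertices in $R$. Let $W_{\mathsf P}$ be the cost function of $\mathsf P$, and let $H^w$ be the residual set at the leaf reached by $x^w$.

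For $0\le c\le2$ we have $\E\max\{|R|,a_1\}^c=O(a_1^c)$, and the same holds for $R'$ and $a_2$. Moreover, a pair lies in $R$ with probability $r_1^2$. Hence every input satisfies
\begin{equation}\label{eq:planmean}
\sum_{w\in A}\ \E_{R,\mathsf P}\big[W_{\mathsf P}(x^w)+\theta_1^2|H^w|\big]\le\wt O(n\Phi_1)+O(r_1^2D_1).
\end{equation}

\emph{Step 1: two searches cover every exposed triangle.} Define the $[0,1]$-valued functions
\[
g^{(1)}_R=\E_{\mathsf P}\max_{w\in A}f_{\Delta_1[R]\setminus H^w}(x^w,y),\qquad g^{(2)}_{Y,R'}=\E_{\mathsf P}\max_{w\in A}f_{H^w\cap\Delta_2[R']}(x^w,y),
\]
and
\[
G_1=\max_{|K|=2}\E_R[g^{(1)}_R\mid K\subseteq R],\qquad G_{2,Y}=\max_{|K|=2}\E_{R'}[g^{(2)}_{Y,R'}\mid K\subseteq R'].
\]
Suppose that $uvw$ is exposed and $K=\{u,v\}\subseteq R'$. For every plan, the pair $uv$ lies in $\Delta_1[R]\setminus H^w$ or in $H^w\cap\Delta_2[R']$. So $g^{(1)}_R+g^{(2)}_{Y,R'}\ge1$. The law of $R$ given $K\subseteq R'$ equals its law given $K\subseteq R$. Taking expectations gives $G_1+\E_YG_{2,Y}\ge1$. By (R2), it suffices to bound the costs of $G_1$ and $\E_YG_{2,Y}$.

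\emph{Step 2: the first search.} Consider a class of inputs that agree on the first signatures of $R$. The distribution of $\mathsf P$ is the same throughout this class. For each plan and each $w$, apply (R5) to the tree of the plan run on $x^w$. By (R2), $g^{(1)}_R$ then has cost
\[
\sum_{w\in A}\E_{\mathsf P}\big[\wt O(j^2)+2W_{\mathsf P}(x^w)\big]
\]
within the class. Apply Lemma~\ref{lem:hide} with the first signatures as blocks, $N=2n$, $h=2$ and $k=2nL_1$. By~\eqref{eq:planmean}, $G_1$ has cost
\[
\wt O\big(a_1^2L_1^2+n^2L_1^2/a_1+n^3\Phi_1/a_1^2+D_1\big).
\]

\emph{Step 3: the second search.} Consider a class of inputs that agree on the first signatures of $Y$ and on the second signatures of $R'$. These determine both $\Delta_1[R]$ and $\Delta_2[R']$. For a plan and an apex $w$, the set $H^w\cap\Delta_2[R']$ is therefore fixed within each leaf of the plan's tree. Apply Theorem~\ref{thm:general}(ii) to this set, with parameters $(n',j,\theta_2)$, where $n'=\max\{|R'|,a_2\}$. By (R5) and (R2), $g^{(2)}_{Y,R'}$ has cost
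\[
W_{Y,R'}=\sum_{w\in A}\Big(\wt O\big(j^2+\Gamma(n',j,\theta_2)\big)+O\Big(\theta_2\E_{\mathsf P}|H^w[R']|+\frac{B_{\Delta_2[R']}(x^w)}{\theta_2}\Big)\Big)
\]
within the class. Given $R$, the plan is independent of $R'$, so $\E|H^w[R']|=(r_2/r_1)^2\,\E|H^w|$. Since $\theta_2=\theta_1^2$, inequality~\eqref{eq:planmean} gives
\[
r_2^{-2}\E_{Y,R'}W_{Y,R'}\le\wt O\big(n^3\Phi_2/a_2^2+n^3\Phi_1/a_1^2+D_1+D_2/\theta_2\big).
\]
Now fix $Y$. Within each class of inputs that agree on the first signatures of $Y$, apply Lemma~\ref{lem:hide} with the second signatures as blocks, $h=2$ and $k=2nL_2$. These classes are the leaves of a tree of depth at most $|Y|L_1$. By (R5), $G_{2,Y}$ has cost
\[
O\big(|Y|^2L_1^2+a_2^2L_2^2+n^2L_2^2/a_2+r_2^{-2}\E_{R'}W_{Y,R'}\big).
\]
Finally, average over $Y$ with (R2), and use $\E|Y|^2=O(a_1^2)$.
\end{proof}

\subsection{The Halving Chain}

\begin{theorem}\label{thm:triangle}
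There is a bounded-error quantum algorithm that decides whether an $n$-vertex graph contains a triangle with $\wt O(n^{5/4-1/380})$ queries to its adjacency matrix.
\end{theorem}

\begin{proof}
Let $X=X_0\supseteq X_1\supseteq\cdots$ be a random chain in which each set is a subset of rate $1/2$ of the previous one. Only its first $O(\log n)$ sets will be used. For $0\le\ell\le\log_2n$, let $g_\ell$ be the indicator of Lemma~\ref{lem:exposed} for
\[
A=X_\ell,\qquad S_i=X_{\ell+\log_2(n/s_i)}\quad(i=1,2).
\]
Note that $S_1\subseteq S_2\subseteq X_{\ell+1}$.

Suppose that an edge $uv\in U\times V$ lies in a triangle. With probability at least $1/2$, the set $X_{1+\log_2n}$ is empty. In that case, let $\ell$ be the last level at which $u$ and $v$ have a common neighbor. They have none in $S_2$, so $g_\ell=1$. Thus the indicator of having a triangle is at most $2\E\max_\ell g_\ell$. By (R2), it suffices to bound the expected cost of each $g_\ell$ at a fixed triangle-free input.

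The size $|S_i|$ is binomial with mean at most $s_i$, so $\E L_i^2=O(s_i^2)$. Given $A$, the set $S_i$ is a subset of $A$ of rate $\eta=s_i/n$. A pair with $c$ common neighbors in $A$ therefore contributes $c(1-\eta)^c\le1/\eta$ to the expectation of $D_i$. Summing over pairs gives the uniform sampling bound $\E D_i\le n^3/s_i$. Up to constant factors, the expectations of the terms in Lemma~\ref{lem:exposed} are thus at most the following.
\begin{center}
\begin{tabular}{|l|c|c|}\hline
Term & $i=1$ & $i=2$\\ \hline
$a_i^2s_i^2$ & $t^{948}$ & $t^{948}$\\ \hline
$n^2s_i^2/a_i$ & $t^{862}$ & $t^{934}$\\ \hline
$n^3\Phi_i/a_i^2$ & $t^{576+372}=t^{948}$ & $t^{624+324}=t^{948}$\\ \hline
$n^3/s_1$ and $n^3/(s_2\theta_2)$ & $t^{948}$ & $t^{948}$\\ \hline
\end{tabular}
\end{center}
So the indicator of having a triangle has cost $\wt O(t^{948})$ at every triangle-free input. By Lemma~\ref{lem:adv}, the number of queries is $\wt O(t^{474})=\wt O(n^{5/4-1/380})$.
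\end{proof}

\end{document}
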